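\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}

\title[Minimal hypersurfaces of infinitely many topological types]
{Minimal hypersurfaces of infinitely many topological types in every round sphere}
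\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 3$, we show that the round sphere $\bS^{n+1}$ contains smooth closed embedded minimal hypersurfaces diffeomorphic to $\#_g(S^1\times S^{n-1})$ with $g$ arbitrarily large. This answers a question of Hsiang in all dimensions; the answer was known for $n+1\leq 7$. The hypersurfaces come from an equivariant min-max construction. A bound on the equivariant Morse index gives their regularity along the orbits of codimension three. At the fixed points of the action, where stable singular cones exist, singularities are excluded by a compactness argument in which the symmetry group grows.
\end{abstract}

\maketitle

\section{Introduction}

In 1970, Lawson \cite{Law} proved that every closed orientable surface can be minimally embedded in the round $\bS^3$. Much less is known about the topology of closed embedded minimal hypersurfaces in $\bS^{n+1}$ for $n\geq3$. Most examples are found by using symmetry to reduce the problem to an ordinary differential equation. This method gave the non-equatorial hyperspheres of Hsiang \cite{Hs83}, the hypertori of Carlotto--Schulz \cite{CS}, and the product hypersurfaces of Firester--Tsiamis \cite{FT} and Lai--Wei \cite{LW}. Very recently, Qin--Wang--Zhou \cite{QWZ} found non-equatorial hyperspheres in the dimensions that had remained open. In a given dimension, these constructions produce only finitely many diffeomorphism types. The following question goes back to Hsiang \cite{Hs93}; see also \cite{W26}.

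\begin{question}\label{Q}
Given $n\geq3$, does $\bS^{n+1}$ contain smooth closed embedded minimal hypersurfaces of infinitely many topological types?
\end{question}

In $\bS^4$, such families were obtained by Kapouleas--Zou \cite{KZ} by doubling the equator, and by T.~Wang \cite{W26} among circle bundles and Seifert manifolds. The work closest to ours is due to Ko \cite{Ko}. For $4\leq n+1\leq7$, he used equivariant isotopy min-max, with the symmetry of $SO(n-1)$ and a dihedral group, to construct minimal connected sums of arbitrarily many copies of $S^1\times S^{n-1}$. To our knowledge, Question \ref{Q} has been open for $n+1\geq 8$, where min-max hypersurfaces may be singular.

In this paper, we answer the question in every dimension.

\begin{theorem}\label{Thm: main}
For every $n\geq3$ there is $m_0=m_0(n)$ with the following property. For each integer $m\geq m_0$, there is a smooth closed embedded minimal hypersurface $\Sigma_m\subset\bS^{n+1}$ such that
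\begin{itemize}
\item[(i)] $\Sigma_m$ is diffeomorphic to $\#_g(S^1\times S^{n-1})$ for some $g\geq 2m-2$;
\item[(ii)] $\mH^n(\Sigma_m)<2.6\,\mH^n(\bS^n)$.
\end{itemize}
\end{theorem}

In particular, in every dimension $n+2\geq5$, Euclidean space contains minimal hypercones with an isolated singularity, with density less than $2.6$, and with infinitely many topological types of links. We do not determine $g$ exactly, and in this respect \cite{Ko} is more precise in its range of dimensions. The constant $m_0$ comes from a compactness argument and is not explicit.

The proof has two ingredients, which we now describe.

\subsection{Equivariant index and regularity}

Our starting point is an idea in T.~Wang's work \cite{W24} on the Morse index of equivariant min-max hypersurfaces. A $k$-parameter equivariant min-max bounds only the \emph{equivariant} index by $k$. Nevertheless, equivariant stability implies ordinary stability near an orbit. Since the singular set is a union of orbits, regularity is then governed by the codimension of the orbits, and not by the ambient dimension. As in \cite{W24}, we localize by means of Pitts' argument with concentric annuli.

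We apply this idea to a group $G_m=O(n-1)\times\Gamma_m$, where $\Gamma_m\subset O(3)$ has order $4m$. Half of the elements of $G_m$ are required to exchange the two sides of the hypersurface. We run a mountain pass between two opposite hemispheres, through the unions of the equator with the hypersurfaces $S^2\times S^{n-2}$. This is modeled on the configuration of a plane and a sphere, which was used for self-shrinkers by Kapouleas--Kleene--M\o ller \cite{KKM} and, within Ketover's equivariant min-max theory \cite{Ket}, by Buzano--Nguyen--Schulz \cite{BNS}. A configuration of this kind also appears in \cite{Ko}. We work with the Allen--Cahn energy, following Guaraco \cite{Gua}; see Caju--Gaspar--Marx-Kuo \cite{CGM} for its equivariant theory.

The index bound gives no stability at a point fixed by an element that exchanges the sides. At such a point, however, the density must be odd. The area bound makes it less than three, so it equals one.

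\subsection{Compactness and the fixed sphere}

The orbits of $G_m$ have codimension three, except on the sphere $\bS^2$ fixed by $O(n-1)$, where they are finite. Thus the hypothesis of \cite{W24}, that all orbits have codimension at most seven, fails for $n\geq7$. The difficulty is genuine: the cone over $S^1\times S^{n-2}$ has the symmetry of the problem at such a point, and it is stable for $n\geq7$.

We therefore do not use stability on the fixed sphere. Instead, we let $m\to\infty$. The limit varifold gains a circle of symmetries, which makes its tangent cones on the fixed sphere explicit. It also contains the equator, and what remains has too little area to support a singular cone. Allard's theorem then gives the regularity for large $m$. The same limit yields the lower bound for $g$.

\subsection{Outline}

Section \ref{Sec: prelim} collects notation and known results. In Section \ref{Sec: minmax}, we carry out the min-max construction. Regularity away from the fixed sphere is proved in Section \ref{Sec: regularity}, and on the fixed sphere in Section \ref{Sec: compactness}. In Section \ref{Sec: topology}, we study the topology and prove Theorem \ref{Thm: main}. The appendix compares the areas of Clifford hypersurfaces.

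\section{Preliminary}\label{Sec: prelim}

Throughout the paper, $n\geq3$ is fixed.

\subsection{Notations in geometric measure theory}

Varifolds have codimension one. We write $\Theta(V,\xi)$ for the density of $V$ at $\xi$, and $\reg V$, $\sing V$ for the regular and singular parts of its support. For a varifold in $\bS^{n+1}$, set
\[
\A(V):=\|V\|(\bS^{n+1})/\mH^n(\bS^n).
\]
If $V$ is stationary, then so is the cone over $V$ in $\R^{n+2}$, and its density at the vertex is $\A(V)$. The monotonicity formula gives
\begin{equation}\label{Eq: density}
\Theta(V,\xi)\leq\A(V)\qquad\text{for all }\xi\in\bS^{n+1}.
\end{equation}
If a compact Lie group $K$ of isometries preserves $V$, then each tangent cone at $\xi$ is invariant under the stabilizer $K_\xi$ and under the translations along $T_\xi(K\cdot\xi)$.

We use two standard regularity theorems for stationary integral varifolds.

\begin{itemize}
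\item[(R1)] (Allard \cite{All}.) There is $\delta=\delta(n)>0$ such that $V$ is smooth with multiplicity one near each point of its support with density less than $1+\delta$. Applied to the cone over $V$, this shows that $1<\A(V)<1+\delta$ is impossible. The density is upper semicontinuous under convergence of stationary varifolds. Near a point where the limit has density one, the convergence is smooth and has one sheet.
\item[(R2)] (Schoen--Simon \cite{SS}, Wickramasekera \cite{Wic}.) If $\reg V$ is stable and $\mH^{n-1}(\sing V)=0$ in an open set, then $\dim\sing V\leq n-7$ there. The same bound holds for limits of such varifolds with locally bounded mass, including limits of rescalings.
\end{itemize}
Here $\dim$ is the Hausdorff dimension, and a set of negative dimension is empty.

\begin{definition}
A \emph{pair} $(V,\Omega)$ consists of a stationary integral varifold $V$ and a set $\Omega$ of locally finite perimeter whose reduced boundary agrees, up to an $\mH^n$-null set, with the set where $V$ has odd multiplicity. An isometry $\gamma$ with $\gamma_\#V=V$ \emph{preserves} the pair if $\gamma\Omega=\Omega$, and \emph{reverses} it if $\gamma\Omega$ is the complement of $\Omega$, up to null sets.
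\end{definition}

The indicator function of $\Omega$ is locally constant outside $\spt\|V\|$. Hence every fixed point of a reversing isometry lies in $\spt\|V\|$.

White \cite{Wh} proved that if integral varifolds converge with locally bounded first variations, and the associated mod $2$ flat chains are cycles, then these chains converge to the chain associated with the limit. Therefore a sequence of pairs with locally bounded masses subconverges to a pair, and the same holds for rescalings. In particular, each tangent cone of a pair is part of a pair. If a reversing isometry fixes the base point, then its differential reverses this tangent pair.

\begin{lemma}\label{Lem: parity}
Let $(C,\Omega)$ be a pair in $\R^{n+1}$ that is reversed by an orthogonal involution $\iota$ with fixed subspace $L$. Suppose $C=\sum_i\theta_i|H_i|$ is a finite sum of distinct hyperplanes containing $L$. Then $\sum_i\theta_i$ is odd.
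\end{lemma}

\begin{proof}
Take $q\notin\bigcup_iH_i$. The normal of each $H_i$ lies in $L^\perp$, so $H_i$ separates $q$ from $\iota q$. A generic path from $q$ to $\iota q$ thus crosses each $H_i$ an odd number of times. It enters or leaves $\Omega$ exactly when it crosses a hyperplane with $\theta_i$ odd. Since just one of its endpoints is in $\Omega$, the number of such hyperplanes is odd.
\end{proof}

\begin{lemma}\label{Lem: cohom one}
Let $k\geq2$.
\begin{itemize}
\item[(i)] An $O(k)$-invariant stationary integral varifold in $\bS^k\subset\R^k\times\R$ is an integer multiple of the equator $\bS^{k-1}$.
\item[(ii)] An $O(k)\times O(2)$-invariant stationary integral varifold in $\bS^{k+1}\subset\R^k\times\R^2$ is an integer multiple of the minimal Clifford hypersurface $S^{k-1}\times S^1$.
\end{itemize}
\end{lemma}

\begin{proof}
In both cases the principal orbits are hypersurfaces, and the two other orbits have codimension at least two and carry no mass. The support is a union of orbits and has finite area. So the principal orbits that it contains are isolated from each other, and each of them is minimal. Exactly one principal orbit is minimal.
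\end{proof}

\subsection{The symmetry groups}

Write the points of $\bS^{n+1}\subset\R^{n-1}\times\R^3$ as $(x,y)$, with $y=(w,z)\in\C\times\R$. For $m\geq2$, let $\Gamma_m\subset O(3)$ be generated by
\[
\kappa(w,z)=(\bar w,z),\qquad \sigma(w,z)=(e^{i\pi/m}w,-z),
\]
and let $G_m:=O(n-1)\times\Gamma_m$ act on $\bS^{n+1}$. Define $\chi:G_m\to\{\pm1\}$ by $z\circ\gamma=\chi(\gamma)z$. We call $\gamma$ \emph{odd} if $\chi(\gamma)=-1$. The kernel of $\chi$ is $G_m^+=O(n-1)\times\langle\kappa,\sigma^2\rangle$.

The odd elements of $\Gamma_m$ are $\sigma^j$ and $\sigma^j\kappa$ with $j$ odd. The first fixes only the origin of $\R^3$. The second is the half-turn about the line $\ell_j=\{z=0,\ w\in\R e^{ij\pi/2m}\}$. There are $m$ such lines. Set
\[
E:=\{z=0\},\qquad F:=\{x=0\},\qquad R_m:=\Big\{(x,y): y\in\bigcup_{j\text{ odd}}\ell_j\Big\}.
\]
Thus $E$ is an equator, $F$ is a two-sphere, and $R_m\subset E$ is the set of points fixed by some odd element. The orbits outside $F$ have dimension $n-2$.

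\subsection{Clifford hypersurfaces}

Let $\Theta_{p,q}$ be the area of the minimal Clifford hypersurface $S^p\times S^q\subset\bS^{p+q+1}$, divided by $\mH^{p+q}(\bS^{p+q})$. It is the density at the vertex of the cone over this hypersurface. Put $\beta:=\Theta_{2,n-2}$. The following lemma is proved in Appendix \ref{Sec: appendix}.

\begin{lemma}\label{Lem: Clifford}
We have $\beta<1.6$ and $\beta<\Theta_{1,n-2}$.
\end{lemma}

\section{Equivariant min-max construction}\label{Sec: minmax}

In this section and the next, $m\geq2$ is fixed, and we write $G=G_m$ and $G^+=G_m^+$.

\subsection{Equivariant min-max setting}

Let $W$ be a smooth even function that equals $\frac9{32}(1-t^2)^2$ on $[-1,1]$, and whose second derivative lies between two positive constants for $|t|\geq1$. Then $\int_{-1}^1\sqrt{2W}=1$. We consider the Allen--Cahn energy
\[
\mE_\eps(u):=\int_{\bS^{n+1}}e_\eps(u),\qquad e_\eps(u):=\frac{\eps|\nabla u|^2}{2}+\frac{W(u)}{\eps},
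\]
on the Hilbert space
\[
X:=\{u\in H^1(\bS^{n+1}): u\circ\gamma=\chi(\gamma)u\text{ for all }\gamma\in G\}.
\]
The functional $\mE_\eps$ is $C^2$, satisfies the Palais--Smale condition, and has Fredholm Hessian. By symmetric criticality, its critical points on $X$ solve $\eps^2\Delta u=W'(u)$. They are smooth and satisfy $|u|\leq1$. The second variation at $u$ is
\[
Q_u(\phi)=\int\eps|\nabla\phi|^2+\eps^{-1}W''(u)\phi^2 .
\]
The \emph{equivariant index} of $u$ is the index of $Q_u$ on $X$. We say that $u$ is \emph{stable} in an open set $U$ if $Q_u(\phi)\geq0$ for all $\phi\in C_c^\infty(U)$, with no symmetry imposed on $\phi$.

We will use the following convergence theorem.

\begin{theorem}[Hutchinson--Tonegawa \cite{HT}, Tonegawa--Wickramasekera \cite{TW}; see \cite{Gua} for manifolds]\label{Thm: AC}
Let $u_j$ be critical points of $\mE_{\eps_j}$ with $|u_j|\leq1$ and bounded energy, where $\eps_j\to0$. After passing to a subsequence, there is a pair $(V,\Omega)$ such that $u_j\to 2\cdot\mathbf 1_\Omega-1$ in $L^1$, and $e_{\eps_j}(u_j)\,d\mH^{n+1}\to\|V\|$ as measures. If infinitely many $u_j$ are stable in an open set $U$, then $\dim(U\cap\sing V)\leq n-7$ and $U\cap\reg V$ is stable.
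\end{theorem}

By truncating the one-dimensional solution, we choose smooth odd functions $h_\eps:\R\to[-1,1]$ with $h_\eps>0$ on $(0,\infty)$, $h_\eps(t)=1$ for $t\geq\sqrt\eps$, and $\int_\R e_\eps(h_\eps)\to1$ as $\eps\to0$. Set $a_\eps:=h_\eps(\arcsin z)\in X$. The coarea formula gives
\begin{equation}\label{Eq: endpoint}
\mE_\eps(\pm a_\eps)\leq(1+o(1))\,\mH^n(\bS^n).
\end{equation}
Let $\Pi_\eps$ be the set of continuous paths in $X$ from $a_\eps$ to $-a_\eps$, and define the normalized width
\[
L_\eps:=\frac1{\mH^n(\bS^n)}\ \inf_{\Phi\in\Pi_\eps}\ \max_\tau\ \mE_\eps(\Phi(\tau)).
\]

\subsection{Width estimates}

\begin{proposition}\label{Prop: width}
We have $1<\liminf_{\eps\to0}L_\eps\leq\limsup_{\eps\to0}L_\eps\leq1+\beta$.
\end{proposition}

\begin{proof}
Let $s:=\arcsin|y|\in[0,\pi/2]$. Then $|\nabla s|=1$ almost everywhere, and the level sets of $s$ are the products $S^2(\sin s)\times S^{n-2}(\cos s)$. The largest of them is the minimal one, with area $\beta\mH^n(\bS^n)$. Hence the $G$-invariant functions $b_\tau:=h_\eps(s-\tau)$, for $\tau\in[-1,3]$, satisfy
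\[
\mE_\eps(b_\tau)\leq(1+o(1))\,\beta\,\mH^n(\bS^n)
\]
uniformly in $\tau$. For $\eps<1$ we have $b_{-1}\equiv1$ and $b_3\equiv-1$. Define
\[
\Phi(\tau):=\min\big\{\max\{a_\eps,-b_\tau\},\ \max\{-a_\eps,b_\tau\}\big\}
=\operatorname{sgn}(a_\eps b_\tau)\min\{|a_\eps|,|b_\tau|\}.
\]
The first expression shows that $\Phi$ is continuous in $H^1$, and the second shows that $\Phi\in\Pi_\eps$. At almost every point, $\Phi(\tau)$ and its gradient agree with those of one of the functions $\pm a_\eps$, $\pm b_\tau$. So $e_\eps(\Phi(\tau))\leq e_\eps(a_\eps)+e_\eps(b_\tau)$, which proves the upper bound.

Since $\int z\,a_\eps>0$, every path in $\Pi_\eps$ contains a function $v$ with $\int zv=0$. If the lower bound fails, there are $\eps_j\to0$ and $v_j\in X$ with
\[
\int zv_j=0,\qquad \limsup_{j\to\infty}\mE_{\eps_j}(v_j)\leq\mH^n(\bS^n).
\]
By the Modica--Mortola theorem \cite{Mod}, a subsequence converges in $L^1$ to $2\cdot\mathbf 1_\Omega-1$, where $\Omega$ has perimeter at most $\mH^n(\bS^n)$. As $\sigma$ maps $\Omega$ to its complement, $\Omega$ has half of the total volume. By the equality case of the isoperimetric inequality, it is a hemisphere. Its center is fixed by $G^+$, so $\Omega=\{z>0\}$ or $\Omega=\{z<0\}$. This contradicts $\int zv_j=0$.
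\end{proof}

\subsection{Equivariant min-max theorem}

Denote by $B^G_r(\xi)$ the open $r$-neighborhood of the orbit $G\cdot\xi$.

\begin{definition}
An open set $U\subset\bS^{n+1}$ is \emph{free} if it is $G^+$-invariant and $U\cap\sigma U=\emptyset$.
\end{definition}

\begin{theorem}\label{Thm: minmax}
There is a pair $(V_m,\Omega_m)$ in $\bS^{n+1}$ such that
\begin{itemize}
\item[(i)] it is preserved by $G^+$ and reversed by the odd elements of $G$;
\item[(ii)] $1+\delta\leq\A(V_m)\leq1+\beta<3$, where $\delta$ is given by {\rm(R1)};
\item[(iii)] for each $\xi\notin F$ there is $r>0$ such that $V_m$ is smooth and stable in every free set whose closure lies in $B^G_r(\xi)\setminus G\cdot\xi$.
\end{itemize}
In particular, $R_m\subset\spt\|V_m\|$.
\end{theorem}

\begin{proof}
By \eqref{Eq: endpoint} and Proposition \ref{Prop: width}, for small $\eps$ the min-max level is higher than the energy of the endpoints. The mountain pass theorem with Morse index bound (\cite{LS}, \cite[Chapter 10]{Gho}) gives a critical point $u_\eps\in X$ with energy $L_\eps\mH^n(\bS^n)$ and equivariant index at most one. Apply Theorem \ref{Thm: AC} to a sequence $u_j=u_{\eps_j}$. The limit pair satisfies (i). It satisfies (ii) by Proposition \ref{Prop: width}, (R1) and Lemma \ref{Lem: Clifford}.

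To prove (iii), suppose that $u_j$ is unstable in a free set $U$. Take $\phi_0\in C^\infty_c(U)$ with $Q_{u_j}(\phi_0)<0$, and average it with respect to the Haar probability measure:
\[
\phi:=\Big(\int_{G^+}(\phi_0\circ\gamma)^2\,d\gamma\Big)^{1/2}.
\]
This function is Lipschitz, $G^+$-invariant and compactly supported in $U$. The Cauchy--Schwarz inequality gives $\int|\nabla\phi|^2\leq\int|\nabla\phi_0|^2$, and $W''(u_j)$ is $G$-invariant. Hence $Q_{u_j}(\phi)<0$. Since $U$ is free, the function $\phi-\phi\circ\sigma\in X$ has second variation $2Q_{u_j}(\phi)<0$, and it is supported in $G\cdot U$. Consequently, if $U_1,U_2$ are free and $G\cdot U_1\cap G\cdot U_2=\emptyset$, then $u_j$ is stable in $U_1$ or in $U_2$.

Call a free set \emph{bad} if $u_j$ is unstable in it for all large $j$. Suppose that, for every $r>0$, the set $B_r^G(\xi)\setminus G\cdot\xi$ contains the closure of a bad set. Pick one such set $U_1$, and then pick $U_2$ for a radius smaller than the distance from $U_1$ to $G\cdot\xi$. This contradicts the previous paragraph. So there is $r>0$ for which no free set as in (iii) is bad, and we may assume $B^G_r(\xi)\cap F=\emptyset$.

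In such a set, Theorem \ref{Thm: AC} shows that $\reg V_m$ is stable and $\dim\sing V_m\leq n-7$. But $\sing V_m$ is $G$-invariant, and the orbits outside $F$ have dimension $n-2$. Thus the set contains no singular point.
\end{proof}

\section{Regularity away from the fixed sphere}\label{Sec: regularity}

\begin{proposition}\label{Prop: regularity}
The varifold $V_m$ is smooth in $\bS^{n+1}\setminus F$, and it has multiplicity one along $R_m\setminus F$.
\end{proposition}

\begin{proof}
Fix $\xi=(x,y)\in\spt\|V_m\|\setminus F$, and let $r$ be given by Theorem \ref{Thm: minmax}(iii).

\medskip
{\bf Case 1.} Suppose $\xi\notin R_m$.

No odd element fixes $\xi$, so the orbit $O:=G^+\cdot\xi$ is disjoint from $\sigma O$. A sufficiently thin tubular neighborhood $T$ of $O$ is therefore free, and $\overline T\subset B^G_r(\xi)$. The set $T\setminus O$ is exhausted by annuli to which Theorem \ref{Thm: minmax}(iii) applies. Hence $V_m$ is smooth and stable in $T\setminus O$. If $\xi$ were singular, we would have $T\cap\sing V_m=O$. As $\dim O=n-2$, this contradicts (R2).

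\medskip
{\bf Case 2.} Suppose $\xi\in R_m$.

Let $N$ be the three-dimensional normal space at $\xi$ of the orbit $G\cdot\xi$, so that $T_\xi\bS^{n+1}=N\oplus\R^{n-2}$. The stabilizer $G_\xi$ is $O(n-2)\times\Gamma'$, where $\Gamma'$ is the stabilizer of $y$ in $\Gamma_m$. The factor $O(n-2)$ acts trivially on $N$, and $dy$ identifies the action of $\Gamma'$ on $N$ with its action on $\R^3$. Let $Z\subset N$ be the union of the axes of the odd half-turns in $\Gamma'$. It consists of one line if $y\neq0$, and of $m$ lines if $y=0$.

Take a tangent pair of $(V_m,\Omega_m)$ at $\xi$, with cone $C=C_0\times\R^{n-2}$, where $C_0$ is a cone in $N$. We claim that $C_0$ is smooth away from the origin.

First let $q\in N\setminus Z$. No odd element of $G_\xi$ fixes $q$. Choose a ball $B\subset N$ about $q$, with $0\notin\overline B$, that is disjoint from its images under these elements. By the slice theorem, for small $t>0$ the open set $G^+\cdot\exp_\xi(tB)$ is free, and its closure lies in $B^G_r(\xi)\setminus G\cdot\xi$. So $V_m$ is smooth and stable there. By (R2), the singular set of $C$ in $B\times\R^{n-2}$ has dimension at most $n-7$. It is invariant under translations along $\R^{n-2}$, so it is empty.

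Next let $q\in Z\setminus\{0\}$. An odd half-turn $\iota$ fixes $q$ and reverses the tangent pair, so $q\in\spt\|C\|$. The fixed subspace of $\iota$ in $T_\xi\bS^{n+1}$ is $L=\R q\oplus\R^{n-2}$, which has dimension $n-1$. A tangent cone $C'$ of $C$ at $q$ is invariant under translations along $L$. It is therefore a finite sum of half-hyperplanes bounded by $L$. Since $\iota$ acts by $-1$ on $L^\perp$, opposite half-hyperplanes have equal multiplicities. Thus $C'$ is a sum of hyperplanes containing $L$, and Lemma \ref{Lem: parity} shows that $\Theta(C,q)$ is an odd integer. On the other hand, \eqref{Eq: density} gives
\[
\Theta(C,q)\leq\Theta(C,0)=\Theta(V_m,\xi)\leq\A(V_m)<3 .
\]
Hence $\Theta(C,q)=1$, and $C$ is smooth near $q$ by (R1). This proves the claim.

The link of $C_0$ is now a disjoint union of great circles in a two-sphere, so it is a single great circle. It meets $Z$, where the multiplicity is one. Therefore $\Theta(V_m,\xi)=1$, and (R1) completes the proof.
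\end{proof}

\section{Compactness and regularity on the fixed sphere}\label{Sec: compactness}

We now let $m\to\infty$ along an arbitrary sequence. After passing to a subsequence, $(V_m,\Omega_m)$ converges to a pair $(V_\infty,\Omega_\infty)$.

Let $K:=O(n-1)\times O(2)$, where $O(2)$ acts on $w$. Every element of $K$ is a limit of elements of $G_m^+$, so $K$ preserves the limit pair. The isometries $\sigma\in\Gamma_m$ converge to the reflection $\rho$ across $E$, so $\rho$ reverses the limit pair.

\begin{proposition}\label{Prop: limit}
The limit has the following properties.
\begin{itemize}
\item[(i)] $V_\infty=|E|+V'$, where $V'$ is a nonzero stationary integral varifold with $\A(V')\leq\beta$.
\item[(ii)] $\Theta(V_\infty,\xi)\leq1$ for every $\xi\in F$.
\item[(iii)] $\Theta(V_\infty,\xi_0)=1$ at some point $\xi_0$ with $x\neq0$, $w\neq0$ and $z\neq0$.
\end{itemize}
\end{proposition}

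\begin{proof}
(i) Since $\rho$ reverses the pair, its fixed set $E$ lies in $\spt\|V_\infty\|$. So $V_\infty$ has multiplicity at least one almost everywhere on $E$, and $V':=V_\infty-|E|$ is a stationary integral varifold. Theorem \ref{Thm: minmax}(ii) gives $\delta\leq\A(V')\leq\beta$. By \eqref{Eq: density} and Lemma \ref{Lem: Clifford},
\begin{equation}\label{Eq: off E}
\Theta(V_\infty,\xi)=\Theta(V',\xi)\leq\beta<\min\{2,\Theta_{1,n-2}\}\qquad\text{for all }\xi\notin E .
\end{equation}

(ii) Let $\xi\in F\cap\spt\|V_\infty\|$, and let $C$ be a tangent cone at $\xi$. We have $T_\xi\bS^{n+1}=\R^{n-1}\oplus T_\xi F$.

Suppose first that $\xi$ is one of the two poles $w=0$, $z=\pm1$. Then $K$ fixes $\xi$. By Lemma \ref{Lem: cohom one}(ii), $C$ is a positive multiple of the cone over $S^{n-2}\times S^1$. Hence $\Theta(V_\infty,\xi)\geq\Theta_{1,n-2}$, which contradicts \eqref{Eq: off E}. So the poles are not in the support.

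At any other point of $F$, the orbit $K\cdot\xi$ is a circle with tangent line $\ell\subset T_\xi F$. The cone $C$ is invariant under $O(n-1)$ and under translations along $\ell$. Applying Lemma \ref{Lem: cohom one}(i) to the link of its cross-section, we obtain
\[
C=\theta\,|\R^{n-1}\oplus\ell|
\]
for a positive integer $\theta$. If $\xi\notin E$, then $\theta=1$ by \eqref{Eq: off E}. If $\xi\in E$, then $\R^{n-1}\oplus\ell=T_\xi E$ is the fixed subspace of $d\rho$. In that case $\theta$ is odd by Lemma \ref{Lem: parity}, and $\theta\leq\A(V_\infty)<3$. Again $\theta=1$.

(iii) If $V'$ were supported in $E$, the constancy theorem would make it a positive integer multiple of $|E|$. Then $V_\infty$ would have density at least two on $E\cap F$, contrary to (ii). Hence $\|V_\infty\|$ gives positive measure to the complement of $E$. The sets $\{x=0\}$ and $\{w=0\}$ have dimension less than $n$. At $\|V_\infty\|$-almost every point the density is a positive integer, and outside $E$ it is less than two by \eqref{Eq: off E}. This gives $\xi_0$.
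\end{proof}

\begin{corollary}\label{Cor: smooth}
There is $m_0$ such that, for all $m\geq m_0$,
\begin{itemize}
\item[(i)] $V_m=|\Sigma_m|$, where $\Sigma_m\supset R_m$ is a smooth connected closed embedded minimal hypersurface;
\item[(ii)] $\Sigma_m\setminus R_m$ contains a nonempty connected $G_m^+$-invariant set.
\end{itemize}
\end{corollary}

\begin{proof}
It suffices to prove both statements for large $m$ along any subsequence that converges as above.

Suppose that infinitely many $V_m$ have a singular point $\xi_m$. Then $\xi_m\in F$ by Proposition \ref{Prop: regularity}, and $\Theta(V_m,\xi_m)\geq1+\delta$ by (R1). At an accumulation point of the $\xi_m$, the density of $V_\infty$ is at least $1+\delta$. This contradicts Proposition \ref{Prop: limit}(ii). So $\Sigma_m:=\spt\|V_m\|$ is smooth and embedded for large $m$. It is connected by Frankel's theorem \cite{Fra}. The multiplicity is therefore constant, and it equals one by Proposition \ref{Prop: regularity}.

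For (ii), take $\xi_0$ from Proposition \ref{Prop: limit}(iii). Its orbit $K\cdot\xi_0\cong S^{n-2}\times S^1$ is connected and disjoint from $E$, and $V_\infty$ has density one along it. By (R1), for large $m$, the part of $\Sigma_m$ near this orbit is a single normal graph over a fixed connected $K$-invariant neighborhood of the orbit in $\reg V_\infty$. This graph is connected and disjoint from $E\supset R_m$. It is $G_m^+$-invariant, because $G_m^+\subset K$ and there is only one sheet.
\end{proof}

\section{Topology of the hypersurfaces}\label{Sec: topology}

Fix $m\geq m_0$. The orbit space of $O(n-1)$ is the hemisphere
\[
\bS^3_+:=\{(x,y)\in\bS^{n+1}: x=(x_1,0,\dots,0),\ x_1\geq0\}.
\]
Its boundary is $F$, and $\Gamma_m$ acts on it. Set $P:=\Sigma_m\cap\bS^3_+$.

\begin{lemma}\label{Lem: type}
The set $P$ is a compact connected orientable surface with nonempty boundary $\partial P=\Sigma_m\cap F$. The hypersurface $\Sigma_m$ is diffeomorphic to $\#_g(S^1\times S^{n-1})$, where $g=b_1(P)$.
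\end{lemma}

\begin{proof}
At a point outside $F$, the tangent space of $\Sigma_m$ contains that of the $O(n-1)$-orbit. At a point of $F$, it is an $O(n-1)$-invariant hyperplane, and so it contains $\R^{n-1}$, because $n-1\geq2$. It follows that $\Sigma_m$ is transverse to $F$ and to the three-sphere containing $\bS^3_+$. Thus $P$ is a compact surface with boundary $\Sigma_m\cap F$. It is orientable, being half of a closed surface embedded in $\bS^3$. It is connected, being a quotient of $\Sigma_m$. Its boundary is nonempty since $R_m$ meets $F$.

The coordinate $x$ trivializes the normal bundle of $\partial P$ in $\Sigma_m$, and $x/|x|$ identifies $\Sigma_m\setminus F$ with $(P\setminus\partial P)\times S^{n-2}$. Hence
\[
\Sigma_m\cong(P\times S^{n-2})\cup(\partial P\times D^{n-1})=\partial(P\times D^{n-1}).
\]
The surface $P$ is a disk with $g$ bands attached. So $P\times D^{n-1}$ is an orientable $(n+1)$-dimensional handlebody with $g$ one-handles, whose boundary is $\#_g(S^1\times S^{n-1})$.
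\end{proof}

The set $Y:=R_m\cap\bS^3_+\subset P$ is a star. It consists of $2m$ arcs that start at the point $y=0$ and meet $\partial P$ exactly at their other endpoints.

\begin{lemma}\label{Lem: components}
The set $P\setminus Y$ has at most two connected components.
\end{lemma}

\begin{proof}
Each arc of $Y$ has two sides in $P$. Since $P$ is connected, every component of $P\setminus Y$ is adjacent to at least one of these $4m$ sides. The powers of $\sigma$ permute the arcs transitively. The half-turn about an arc fixes the arc and acts by $-1$ on its normal directions, so it exchanges the two sides. Therefore $\Gamma_m$ acts transitively on the sides, and hence on the components. By Corollary \ref{Cor: smooth}(ii), one component is invariant under $\langle\kappa,\sigma^2\rangle$, which has index two in $\Gamma_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: main}]
Corollary \ref{Cor: smooth} provides the hypersurface $\Sigma_m$. Theorem \ref{Thm: minmax}(ii) and Lemma \ref{Lem: Clifford} give the area bound. By Lemma \ref{Lem: type}, it remains to show that $g=b_1(P)\geq2m-2$.

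Consider the exact sequence of the triple $(P,\,Y\cup\partial P,\,\partial P)$, with coefficients in $\Z_2$:
\[
0\to H_2(P,\partial P)\to H_2(P,Y\cup\partial P)\to H_1(Y\cup\partial P,\partial P)\to H_1(P,\partial P).
\]
The four groups have dimensions $1$, $c$, $2m-1$ and $g$, where $c$ is the number of components of $P\setminus Y$. Thus $g\geq(2m-1)-(c-1)$. By Lemma \ref{Lem: components}, $g\geq2m-2$.
\end{proof}

\appendix

\section{Areas of Clifford hypersurfaces}\label{Sec: appendix}

\begin{proof}[Proof of Lemma \ref{Lem: Clifford}]
Let $\lambda_p:=\mH^p(\bS^p)\,(p/2\pi e)^{p/2}$. Stone \cite{St} showed that $\lambda_p$ is strictly decreasing, with limit $\sqrt2$. The factors of the minimal $S^p\times S^q$ have radii $\sqrt{p/(p+q)}$ and $\sqrt{q/(p+q)}$, so
\[
\Theta_{p,q}=\lambda_p\lambda_q/\lambda_{p+q}.
\]
From $\lambda_1=\sqrt{2\pi/e}$, $\lambda_2=4/e$ and $\lambda_3=2\pi^2(3/2\pi e)^{3/2}$, we get
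\[
1.520<\lambda_1<1.521,\qquad 1.471<\lambda_2<1.472,\qquad 1.453<\lambda_3<1.454 .
\]
Hence $\beta=\lambda_2\lambda_{n-2}/\lambda_n<\lambda_2\lambda_1/\sqrt2<1.6$.

The inequality $\beta<\Theta_{1,n-2}$ is equivalent to $\lambda_{n-1}/\lambda_n<\lambda_1/\lambda_2$. The right side is larger than $1.03$. For $n=3$, the left side is $\lambda_2/\lambda_3<1.02$. For $n\geq4$, it is less than $\lambda_3/\sqrt2<1.03$.
\end{proof}

\end{document}
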